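\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[letterpaper,hmargin=1in,vmargin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Complex}{\mathbb C}
\newcommand{\Integers}{\mathbb Z}
\newcommand{\mco}{\mathcal O}
\newcommand{\tco}{\tilde{\mathcal O}}
\newcommand{\mcy}{\mathcal Y}
\newcommand{\mcj}{\mathcal J}
\newcommand{\mcd}{\mathcal D}
\newcommand{\mci}{\mathcal I}

\title[Resonant rigidity for planar obstacles]{Resonant rigidity for a dense class of planar obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper asks whether a smooth connected obstacle in the plane is determined by the resonances of its exterior Dirichlet Laplacian. We prove that it is, up to congruence and among all smooth connected obstacles, whenever its exterior Riemann map is a Laurent polynomial. Such obstacles are dense in the $C^\infty$ topology. The degree is arbitrary, and there is no hypothesis of symmetry, convexity, nontrapping or genericity. For every obstacle with real-analytic boundary, we show that the resonances determine the modulus of each Laurent coefficient of the Riemann map. Only the resonances in an arbitrarily small neighborhood of $0$ are used, and the same results hold for the scattering phase.
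\end{abstract}

\maketitle

\section{Introduction}

This paper proves a uniqueness theorem for the inverse resonance problem in the plane. Christiansen \cite{ch} showed that resonances are rigid in even dimensions. For a Schr\"odinger operator on $\mathbb R^2$ with a bounded, real, compactly supported potential, they determine the determinant of the scattering matrix, the Sobolev regularity of the potential, and whether it vanishes. The question behind such results is whether the resonances determine the scatterer itself. We study this for hard-core scatterers, that is, for Dirichlet obstacles, where it is the exterior form of Kac's question about drums. We answer it for every member of an explicit dense class of shapes.

By an \emph{obstacle} we mean a compact set $\mco\subset\Complex$ bounded by a $C^\infty$ Jordan curve. The cut-off resolvent of the Dirichlet Laplacian on $\Complex\setminus\mco$ continues meromorphically from $0<\arg\lambda<\pi$ to the logarithmic cover $\Lambda$ of $\Complex\setminus\{0\}$. Its poles are the resonances. Two obstacles are \emph{isoresonant near $0$} if, for some $\delta>0$, they have the same resonances in $\{\lambda\in\Lambda:|\lambda|<\delta\}$, with the same multiplicities. They are \emph{isophasal} if their scattering matrices have the same determinant for all $\lambda>0$.

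Let
\begin{equation}\label{eq:Phi}
\Phi(w)=c\Big(w+b_0+\sum_{k\ge1}b_kw^{-k}\Big),\qquad c>0,
\end{equation}
be the conformal map of $\{|w|>1\}$ onto $\Complex\setminus\mco$. We call $\mco$ a \emph{polynomial obstacle} if this sum is finite. Its degree is the largest $D\geq 1$ with $b_D\neq0$, or $0$ for a disc.

\begin{thm}\label{thm:main}
Let $\mco$ be a polynomial obstacle and let $\tco$ be any obstacle. If $\mco$ and $\tco$ are isoresonant near $0$, or isophasal, then they are congruent.
\end{thm}

Truncating \eqref{eq:Phi} shows that every obstacle is a $C^\infty$ limit of polynomial ones. Thus Theorem \ref{thm:main} covers shapes which have no symmetry, are far from convex, and trap rays. No values of the coefficients are excluded, and $\tco$ is not assumed to be polynomial, analytic, or close to $\mco$.

Hassell and Zworski \cite{ha-zw} proved that the ball in $\mathbb R^3$ is determined by its resonances. In the plane, Hassell and Zelditch \cite{ha-ze} proved that isophasal classes of obstacles are compact. Zelditch \cite{ze} showed that, under nondegeneracy conditions, a mirror symmetric pair of analytic obstacles is determined by its resonances among such pairs. We have not found a published result which determines a connected obstacle other than a ball among all smooth ones. For the interior problem, see \cite{g-w-w} for counterexamples with corners and \cite{he-ze} for the determination of ellipses of small eccentricity.

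The first step towards Theorem \ref{thm:main} applies to all analytic obstacles.

\begin{thm}\label{thm:moduli}
Suppose $\partial\mco$ is real-analytic, and that $\mco$ and $\tco$ are isoresonant near $0$ or isophasal. Then $\partial\tco$ is real-analytic, $\tilde c=c$, and $|\tilde b_k|=|b_k|$ for every $k\ge1$.
\end{thm}

In particular, the resonances of an analytic obstacle determine its rotational symmetries, and whether it is polynomial.

The main technical result concerns the Grunsky matrix $\Gamma=(\sqrt{jk}\,\gamma_{jk})_{j,k\ge1}$, where
\begin{equation}\label{eq:grunsky}
\log\frac{\Phi(w)-\Phi(v)}{c(w-v)}=-\sum_{j,k\ge1}\gamma_{jk}w^{-j}v^{-k}.
\end{equation}
Let $\Gamma^{(m,p)}$ consist of the first $m$ rows and $p\le\infty$ columns of $\Gamma$, and set
$$H_{m,p}=\det\big(I-\Gamma^{(m,p)}(\Gamma^{(m,p)})^*\big).$$

\begin{thm}\label{thm:grunsky}
Let $\mco$ and $\tco$ be polynomial obstacles which are isoresonant near $0$ or isophasal. Then
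$$\frac{H_{m,p}}{H_{m,p-1}}=\frac{\tilde H_{m,p}}{\tilde H_{m,p-1}}\qquad\text{for all } m\ge1,\ p\ge2m+2.$$
\end{thm}

The proof starts from the resonances which accumulate at $0$ on distant sheets of $\Lambda$. They determine a pair of small eigenvalues, as functions of the energy, for each angular momentum $n\ge1$. For a polynomial obstacle, this yields Taylor coefficients in the energy which are rational functions of $n$, up to exponentially small errors. We continue these rational functions to \emph{negative} $n$, and read off Theorem \ref{thm:grunsky} from their poles. A lemma on harmonic functions then recovers $\Phi$.

Several ingredients have precedents. Relations between the sheets of $\Lambda$ are exploited in \cite{ch-hi} and \cite[Section 7]{ch}, and the leading low energy behavior of planar obstacle scattering is found in \cite{ch-da}. Layer potentials are expressed through Faber polynomials and Grunsky coefficients in \cite{ju-li}. Continuation in the angular momentum goes back to Regge. The use of analyticity to extract exact data from asymptotic data is reminiscent of \cite{e-r-t}. Our use of critical values and second derivatives in Section \ref{s:circles} is in the spirit of \cite{cdv}.

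We do not prove uniqueness for all analytic obstacles, and we do not treat disconnected obstacles or bounded potentials.

\subsection{Notational conventions}
A tilde marks an object belonging to $\tco$. The constant $C$ may change from line to line. We identify $\partial\mco$ with the unit circle by $z=\Phi(w)$, $w=e^{i\theta}$, use the measure $d\theta/2\pi$, and write operators as matrices in the basis $w^l$. We set $t=\lambda^2/4$. Conjugates and adjoints are taken for real values of the parameters and then continued. The coefficient of $y^j$ in $f$ is $[y^j]f$. For an index set $U$ we write $x_U=\prod_{l\in U}x_l$ for numbers $x_l$, and $E_U$ for the corresponding columns of a matrix $E$.

\subsection{Organization of the paper}
Section \ref{s:near0} shows that the resonances determine a Fredholm determinant, apart from one factor. Section \ref{s:leading} computes its leading terms. Section \ref{s:high} studies it at high angular momentum and proves Theorem \ref{thm:moduli}. Theorem \ref{thm:grunsky} is proved in Section \ref{s:poles}. Section \ref{s:circles} contains the lemma on harmonic functions, and Section \ref{s:proof} the proof of Theorem \ref{thm:main}.

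\section{Resonances near $0$ and a Fredholm determinant}\label{s:near0}

Let $S(\lambda)$ be the scattering matrix, and let $\mu(\lambda_0)$ be the multiplicity of $\lambda_0\in\Lambda$ as a resonance, that is, the rank of the residue of the resolvent. By \cite[Theorem 4.5]{ch-hi}, the order of vanishing of $\det S$ at $\lambda_0$ is $\mu(\overline{\lambda_0})-\mu(\lambda_0)$, where $\overline\lambda=|\lambda|e^{-i\arg\lambda}$. Hence either hypothesis of our theorems implies that, for some $\delta>0$,
\begin{equation}\label{eq:hyp}
\det S/\det\tilde S\ \text{ has no zeros or poles in }\{\lambda\in\Lambda:|\lambda|<\delta\}.
\end{equation}
We assume \eqref{eq:hyp} from now on, and use nothing else.

The single layer operator on $\partial\mco$, with kernel $i\pi H_0^{(1)}(\lambda|z-z'|)$, can be written as $\mcy(t)+\zeta\mcj(t)$. Here $\mcj(t)$ has kernel $J_0(\lambda|z-z'|)$ and $\mcy(t)$ has kernel
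\begin{equation}\label{eq:Ykernel}
(\kappa-\log|z-z'|^2)J_0(\lambda|z-z'|)+W(t|z-z'|^2),
\end{equation}
where $W$ is a real entire function with $W(0)=0$. The number $\kappa$ is real and arbitrary, and $\zeta=i\pi-\log t-\kappa'$, with $\kappa'$ real and depending only on $\kappa$. Thus $\zeta$ is a global coordinate on $\Lambda$, and $\zeta(e^{i\pi}\lambda)=\zeta(\lambda)-2\pi i$.

Fix $\kappa$ so large that, for both obstacles, $\mcy(0):H^{-1/2}\to H^{1/2}$ is a positive isomorphism \cite[Theorem 8.16]{mc}. For small $t$ set
$$A(t)=\mcy(t)^{-1}\mcj(t),\qquad \mcd(t,\zeta)=\det(I+\zeta A(t)).$$
The operator $A(0)$ has rank one. Its nonzero eigenvalue continues to a holomorphic eigenvalue $a_0(t)$ of $A(t)$.

For $l\ge0$ let
$$\varphi_l=\sum_{k\ge0}\frac{(-t)^k\,l!}{k!\,(l+k)!}\,z^{l+k}\bar z^k,\qquad \varphi_{-l}=\overline{\varphi_l},\qquad d_{\pm l}=\frac{t^l}{(l!)^2}.$$
The addition theorem for Bessel functions says that
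\begin{equation}\label{eq:addition}
\mcj(t)=\sum_{l\in\Integers}d_l\,\varphi_l\varphi_l^*.
\end{equation}
With $G_{ll'}(t)=\langle\mcy(t)^{-1}\varphi_{l'},\varphi_l\rangle$, it follows that
\begin{equation}\label{eq:minors}
\mcd(t,\zeta)=\sum_{U\subset\Integers\text{ finite}}\zeta^{|U|}d_U\det\big(G_{ll'}(t)\big)_{l,l'\in U}.
\end{equation}
This converges absolutely, since $\|\varphi_l\|_{H^{1/2}}\le C^{|l|+1}$. The finite sections of $G(0)$ are positive definite. For $n\ge1$, let $\Sigma_n$ be the $2\times2$ Schur complement of $G(0)$ on $\{\pm n\}$ with respect to $\{|l|<n\}$.

\begin{prop}\label{p:det}
For each $n\ge1$, the matrices $\Sigma_n$ and $\tilde\Sigma_n$ have the same eigenvalues. Moreover, for small $t$,
\begin{equation}\label{eq:samedet}
\frac{\mcd(t,\zeta)}{1+\zeta a_0(t)}=\frac{\tilde\mcd(t,\zeta)}{1+\zeta\tilde a_0(t)}.
\end{equation}
\end{prop}

\begin{proof}
For small $\lambda>0$ we have $S=I-2\pi i\,\mathcal E(\mcy+\zeta\mcj)^{-1}\mathcal E^*$, where $\mathcal E$ is the far field map, normalized so that $\mathcal E^*\mathcal E=\mcj$; see, for example, \cite{ec-pi}. Hence $f(\lambda)=\mcd(\lambda^2/4,\zeta(\lambda))$ satisfies
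$$f(e^{i\pi}\lambda)=\det S(\lambda)\,f(\lambda).$$
If $0\le\arg\lambda\le\pi$ and $|\lambda|$ is small, then $\lambda^2$ is not an interior Dirichlet eigenvalue. The single layer operator is then invertible, so $f(\lambda)\ne0$. By \eqref{eq:hyp} and induction over the sheets, $f$ and $\tilde f$ have the same zeros for small $|\lambda|$, with the same multiplicities.

Fix $n\ge1$. By \eqref{eq:minors}, the function $g(t,s)=t^{n^2}\mcd(t,st^{-n})$ is holomorphic for small $t$ and all $s$, and
\begin{equation}\label{eq:g0}
g(0,s)=\text{const}\cdot s^{2n-1}\det\big(I+s(n!)^{-2}\Sigma_n\big),\qquad\text{const}\neq0.
\end{equation}
On $\Lambda$, the equation $t^n\zeta=s$ takes the form $\zeta e^{-n\zeta}=\text{const}\cdot s$. For $s$ in a small disc about $s_0\ne0$, the branches of the Lambert function give injective holomorphic solutions $\zeta_k(s)$ with $\Re\zeta_k\to\infty$ uniformly as $k\to\infty$. The corresponding functions $t_k(s)$ do not vanish and tend uniformly to $0$.

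For large $k$, the functions $g(t_k(s),s)$ and $\tilde g(t_k(s),s)$ have the same zeros with multiplicity. By Hurwitz's theorem, $g(0,\cdot)$ and $\tilde g(0,\cdot)$ vanish at $s_0$ to the same order $q$. This proves the first assertion.

Let $P(t,s)$ and $\tilde P(t,s)$ be the Weierstrass polynomials of $g$ and $\tilde g$ at $(0,s_0)$. Both are monic of degree $q$ in $s$. If they differ, then $P-\tilde P=t^a(u(s)+O(t))$, where $u$ is a nonzero polynomial of degree less than $q$. But $t_k(s)^{-a}(P-\tilde P)(t_k(s),s)$ has at least $q$ zeros in the disc and converges to $u$. This contradicts Hurwitz's theorem, so $P=\tilde P$.

Consequently, for each $n\geq1$ and small $t$, the operator $A(t)$ has two eigenvalues of exact order $t^n$, and these are also eigenvalues of $\tilde A(t)$. For $t>0$, $A(t)$ is similar to a nonnegative operator. By \eqref{eq:addition} and the min-max principle, its eigenvalues after the first $2n+1$ have sum $O(t^{n+1})$. Therefore
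$$\tr A^j-a_0^j=\tr\tilde A^j-\tilde a_0^j+O(t^{n+1})$$
for all $j,n\ge1$. These functions are holomorphic at $t=0$, so the error vanishes. This gives \eqref{eq:samedet}.
\end{proof}

\section{The leading terms and the Grunsky matrix}\label{s:leading}

We use standard facts about conformal maps from \cite{po1,po2}. The map $\Phi$ extends to a smooth embedding of $\{|w|\ge1\}$. Hence the coefficients in \eqref{eq:grunsky} decrease rapidly, and they decrease exponentially if $\partial\mco$ is analytic. They are symmetric, and $\gamma_{1k}=b_k$. The Faber polynomial $F_l(z)=c^{-l}z^l+\cdots$ is the polynomial part of $\Phi^{-1}(z)^l$ at infinity, and
\begin{equation}\label{eq:faber}
F_l(\Phi(w))=w^l+l\sum_{k\ge1}\gamma_{lk}w^{-k},\qquad l\ge1.
\end{equation}
Put $F_0=1$ and $F_{-l}=\overline{F_l}$.

On the circle $-\log|w-v|^2=\sum_{l\ne0}|l|^{-1}w^lv^{-l}$. So \eqref{eq:grunsky} and \eqref{eq:Ykernel} show that $\mcy(0)$ preserves the constants, and that $\mcy(0)w^l=F_l/|l|$ for $l\ne0$. For the form $\langle\mcy(0)^{-1}\cdot,\cdot\rangle$, the functions $|l|^{-1/2}F_l$ with $l\neq0$ are therefore orthogonal to $F_0$ and have Gram matrix
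\begin{equation}\label{eq:gram}
\begin{pmatrix}I&\overline\Gamma\\ \Gamma&I\end{pmatrix},
\end{equation}
with the positive indices listed first. Since $\mcy(0)$ is a positive isomorphism, $\|\Gamma\|<1$. In particular $H_{m,p}>0$.

\begin{lemma}\label{l:leading}
We have $\tilde c=c$ and $\tilde H_{n,n}=H_{n,n}$ for all $n$. If $\partial\mco$ is analytic, so is $\partial\tco$.
\end{lemma}

\begin{proof}
The Schur complement $\Sigma_n$ is $nc^{2n}$ times the corresponding Schur complement of \eqref{eq:gram}. Both diagonal entries of the latter equal
$$\alpha_n=1-\big\langle\big(I-\Gamma^{(n-1,n-1)}(\Gamma^{(n-1,n-1)})^*\big)^{-1}v_n,v_n\big\rangle,\qquad v_n=(\Gamma_{jn})_{j<n}.$$
Thus $|v_n|^2\le1-\alpha_n\le C|v_n|^2$, and $\alpha_n\to1$. By Proposition \ref{p:det}, $c^{2n}\alpha_n=\tilde c^{2n}\tilde\alpha_n$. It follows that $c=\tilde c$ and $\alpha_n=\tilde\alpha_n$. Also,
$$H_{n,n}=\prod_{j=1}^n\det\big(j^{-1}c^{-2j}\Sigma_j\big)=\tilde H_{n,n}.$$

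If $\partial\mco$ is analytic, then $n|\tilde b_n|^2\le|\tilde v_n|^2\le1-\alpha_n\le Ce^{-n/C}$ for $n\geq2$. So $\tilde\Phi$ continues holomorphically across the circle, and $\partial\tco$ is analytic.
\end{proof}

Translations and a common dilation preserve \eqref{eq:hyp}. From now on we therefore assume that $c=\tilde c=1$ and $b_0=\tilde b_0=0$. It is convenient to put $b_{-1}=1$.

\section{The determinant at high angular momentum}\label{s:high}

In this section $\partial\mco$ is analytic, and all functions of $t$ are treated as formal series.

In \eqref{eq:minors}, substitute $\zeta=s\,(n!)^2t^{1/2-n}$. The term of lowest order in $t$ comes from $U=\{|l|<n\}$. Dividing by the lowest order monomial gives a series
$$\Theta_n\in1+t^{1/2}\,\Complex[s,s^{-1}][[t^{1/2}]].$$
Let $\Theta_n^{1/2}$ be its square root with leading term $1$, and set
$$r_n(t)=t^{-1/2}\,\frac{[s^1]\Theta_n^{1/2}}{[s^0]\Theta_n^{1/2}}.$$
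This is a power series in $t$. It does not change if $\Theta_n$ is multiplied by a series independent of $s$. After our substitution $1+\zeta a_0=\zeta a_0(1+O(t^{n-1/2}))$, so \eqref{eq:samedet} gives
\begin{equation}\label{eq:samer}
r_n\equiv\tilde r_n\pmod{t^{n-1}}.
\end{equation}

\subsection{A model for $r_n$}
Let $J_{ab}(t)$ be the coefficient of $w^av^{-b}$ in the kernel of $\mcj(t)$. For indices $\nu,\nu',l\in n+\Integers$ define
\begin{gather}
Y_{\nu\nu'}=\sum_l\frac{J_{\nu-l,\nu'-l}}{l},\qquad
\mci w^\nu=\sum_{m\ge-1}\frac{mb_m}{m-\nu}\,w^{\nu-m},\qquad
B=\sum_{k\ge0}\frac{(-t)^k}{k!}\,\overline\Phi^{\,k}\mci^k,\label{eq:model1}\\
T_{\nu l}=[w^{\nu-l}](\Phi(w)/w)^l,\qquad \delta_n=1,\qquad \delta_l=t\,\delta_{l-1}/l^2.\label{eq:model2}
\end{gather}
Here $\overline\Phi$ is multiplication by $\sum_m\overline{b_m}w^m$, and $\mci$ is integration with respect to $z=\Phi(w)$. The matrix $T$ is triangular with $1$ on the diagonal, and its entries are polynomials in $n$.

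Suppose $\mco$ is polynomial. Then at each order in $t$ the sums in \eqref{eq:model1} are finite, and the entries are rational functions of $n$. Given $L\in\mathbb N$, restrict the matrices $Y$, $B$ and $T$ to the index set $\mathcal W=\{n-L,\dots,n+L\}$. With these restrictions, put $E=BT$ and
\begin{equation}\label{eq:tau}
\tau_i(n,t)=\sum_{U\subset\mathcal W,\ |U|=L+i}\delta_U\det\big(E_U^*Y^{-1}E_U\big),\qquad i=0,1.
\end{equation}
Both series have lowest order $t^{-L(L+1)/2}$. Their quotient is a power series in $t$ whose coefficients are rational in $n$.

\begin{prop}\label{p:model}
Let $n\to\infty$ through the integers.
\begin{enumerate}
\item[(a)] There is a rational function $\rho$, independent of $\mco$, such that
$$[t^1]\,r_n=\rho(n)+2n^2\sum_{1\le m\le n/2}\frac{m|b_m|^2}{n^2-m^2}+O(e^{-n/C}).$$
\item[(b)] If $\mco$ is polynomial and $N\in\mathbb N$, then for each sufficiently large fixed $L$,
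$$[t^j]\,r_n=[t^j]\,\frac{\tau_1(n,t)}{\tau_0(n,t)}+O(e^{-n/C}),\qquad 0\le j<N.$$
\end{enumerate}
\end{prop}

\begin{proof}
Fix $N\geq2$ and let $n>2N$.

\emph{Step 1: reduction to finitely many indices.} Modulo $t^{N+1/2}$, the only sets contributing to $\Theta_n$ satisfy
$$\{|l|<n-N\}\subset U\subset\{|l|\le n+N\}.$$
Let $\Sigma(t)$ be the Schur complement of $G(t)$ on $\{n-N\le|l|\le n+N\}$ with respect to $\{|l|<n-N\}$. To compute $r_n$ modulo $t^N$, we may replace $\mcd$ by
\begin{equation}\label{eq:window}
\det\big(I+st^{1/2}\diag(\delta_{|l|})\,\Sigma(t)\big),
\end{equation}
since the factor omitted is a power of $s$ times a series independent of $s$.

\emph{Step 2: a Faber basis.} For $l\ge1$ let $p_0=F_l$, and let $p_{k+1}$ be the primitive of $p_k$ in $z$ which has mean zero on the circle. Set
$$u_l=\sum_{k\geq0}\frac{(-t)^k}{k!}\,\bar z^kp_k(z),\qquad u_{-l}=\overline{u_l},\qquad u_0=\varphi_0.$$
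If the primitives were instead taken to vanish at $z=0$, this construction would send $z^l$ to $\varphi_l$. The two choices give functions which differ by $\sum_{k\geq1}(-t)^kp_k(0)\varphi_{-k}/k!$. Also $z^l=\sum_{\nu=0}^lT_{\nu l}F_\nu$, by \eqref{eq:faber}.

It follows that, modulo $t^{N+1}$, the $u_l$ and the $\varphi_l$ with $|l|<n-N$ have the same span. Modulo this span,
$$\varphi_l=\sum_{\nu=n-N}^lT_{\nu l}u_\nu\qquad\text{for }n-N\le l\le n+N,$$
and similarly for negative indices. So $\Sigma$ is obtained by this triangular change of basis from the corresponding Schur complement $\Sigma'$ of
$$G'_{ll'}=\langle\mcy^{-1}u_{l'},u_l\rangle.$$

\emph{Step 3: discarding exponentially small terms.} Call a matrix indexed by $\Integers$ \emph{localized} if its entries satisfy $|M_{jk}|\le C(1+|j|)^Ce^{-|j-k|/C}$. Call it \emph{negligible} if $|M_{jk}|\le Ce^{-(|j|+|k|)/C}$. For series in $t$, these terms refer to each coefficient. The negligible matrices form an ideal in the algebra of localized matrices, and operators with real-analytic kernels are negligible.

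By \eqref{eq:grunsky} and \eqref{eq:Ykernel}, $\mcy$ is the sum of a negligible matrix and the localized matrix $\sum_{l\ne0}|l|^{-1}J_{j-l,k-l}$. By \eqref{eq:faber}, the matrix with columns $u_l$ is localized. Its columns with $l>0$ agree, up to a negligible matrix, with those of $B$, where the term $m=\nu$ is omitted from $\mci$.

Write \eqref{eq:gram} as $I+M$, so that $M$ is negligible and $\|M\|<1$. Then
$$(I+M)^{-1}=I-M+M(I+M)^{-1}M,$$
and the same holds for each finite section, with uniform bounds. Hence $\mcy(0)^{-1}-\diag(|l|)$ is negligible. Likewise, the inverses of the sections of $G'(0)$ differ from $\diag(1/\max(|l|,1))$ by uniformly negligible matrices.

Now expand $\mcy^{-1}$, and the inverse occurring in $\Sigma'$, in powers of $t$. Each Taylor coefficient of $\Sigma'$ is a finite sum of products of uniformly localized matrices, among them the projection onto $\{|l|<n-N\}$. The number of terms and factors is independent of $n$. The entries we need have both indices within $N$ of $\pm n$. Therefore the following three contributions are $O(e^{-n/C})$:
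\begin{itemize}
\item entries joining a positive index to a negative one;
\item products containing a negligible factor;
\item terms in which a summation index moves by more than $n/2$ from its starting point.
\end{itemize}
Thus $\Sigma=\Sigma^+\oplus(\Sigma^+)^{\mathrm t}+O(e^{-n/C})$. Here $\Sigma^+$ is the Schur complement of $T^*B^*Y^{-1}BT$ on $\{n-N,\dots,n+N\}$ with respect to the lower indices, computed from \eqref{eq:model1} and \eqref{eq:model2} with all indices kept within $n/2$ of $n$. The transpose appears because $\mcy$ has a real symmetric kernel.

The coefficients of $r_n$ modulo $t^N$ are polynomials in three kinds of quantities: the Taylor coefficients of $\Sigma$, fixed rational functions of $n$, and the reciprocal of the minor of $\Sigma(0)$ on $\{n-N\le|l|<n\}$. All of these are polynomially bounded in $n$. So, up to $O(e^{-n/C})$, we may replace \eqref{eq:window} by the square of $\det(I+st^{1/2}\diag(\delta_l)\Sigma^+)$. This gives, modulo $t^N$,
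\begin{equation}\label{eq:ratio}
r_n=\frac{\sum_{|U|=N+1}\delta_U\det(\Sigma^+_{ll'})_{l,l'\in U}}{\sum_{|U|=N}\delta_U\det(\Sigma^+_{ll'})_{l,l'\in U}}+O(e^{-n/C}).
\end{equation}

\emph{Step 4: conclusion.} If $\mco$ is polynomial, then each coefficient of $Y$ and $B$ is a band matrix, and $Y$ and $B$ are diagonal at $t=0$. Hence $\Sigma^+$ modulo $t^{N+1}$ involves only indices within a bounded distance of $n$. For large $L$, the reduction of Step 1, applied to \eqref{eq:tau}, shows that $\tau_1/\tau_0$ agrees modulo $t^N$ with the quotient in \eqref{eq:ratio}. This proves (b).

For (a), note that $B^*Y^{-1}B=\diag(\nu)+O(t)$, and that $T_{l-1,l}=lb_0=0$. In the denominator of \eqref{eq:ratio} the leading set is $\{l<n\}$. The only set of relative order $t$ is obtained from it by replacing $n-1$ with $n$, and it contributes the factor $1+t/(n(n-1))$. The numerator similarly has a factor $1+t/(n(n+1))$.

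The quotient of the two leading minors is
$$(B^*Y^{-1}B)_{nn}+O(t^2)=n+t\big(2n\Re\dot B_{nn}-n^2\dot Y_{nn}\big)+O(t^2),$$
where a dot denotes the coefficient of $t$. The kernel of $\dot\mcj$ is $-|\Phi(w)-\Phi(v)|^2$. Hence, summing over $-1\le m\le n/2$ and ignoring errors $O(e^{-n/C})$,
$$\dot B_{nn}=\sum_m\frac{m|b_m|^2}{n-m},\qquad
\dot Y_{nn}=\sum_m|b_m|^2\Big(\frac1{n-m}+\frac1{n+m}-\frac2n\Big).$$
Therefore $2n\dot B_{nn}-n^2\dot Y_{nn}=2n^2\sum_mm|b_m|^2/(n^2-m^2)$. The term $m=-1$ does not depend on $\mco$, and (a) follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:moduli}}
By Lemma \ref{l:leading}, both boundaries are analytic and $c=\tilde c$. Put $x_m=|b_m|^2-|\tilde b_m|^2$, which decays exponentially. By \eqref{eq:samer} and Proposition \ref{p:model}(a),
$$\sum_{1\le m\le n/2}\frac{mx_m}{n^2-m^2}=O(e^{-n/C}).$$
The left side has the asymptotic expansion $\sum_{j\ge0}n^{-2j-2}\sum_mm^{2j+1}x_m$, so all these moments vanish. The real-analytic function $\sum_mx_m\sin m\theta$ then vanishes to infinite order at $\theta=0$. Hence $x_m=0$ for all $m$. \qed

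\section{Poles at negative angular momentum}\label{s:poles}

In this section we prove Theorem \ref{thm:grunsky}. Fix $m\ge1$ and $p\ge2m+2$, and let $D\ge1$ bound the degrees of both obstacles. Take $N=2m(m+1)+1$, and choose $L\ge p+mD$ so large that Proposition \ref{p:model}(b) holds for both. Set
$$\sigma_i(n,t)=t^{L(L+1)/2}\,\tau_i(n,t)\det Y,\qquad i=0,1.$$
These are power series in $t$ whose coefficients are rational in $n$. Two rational functions which differ by $O(e^{-n/C})$ at the positive integers are equal. Hence \eqref{eq:samer} gives
\begin{equation}\label{eq:cross}
\sigma_1\tilde\sigma_0\equiv\tilde\sigma_1\sigma_0\pmod{t^N}
\end{equation}
identically in $n$.

Now put $n=-p+\epsilon$, and expand all coefficients in Laurent series at $\epsilon=0$. Give the monomial $t^a\epsilon^b$ the \emph{weight} $a+(m+\frac12)b$.

\begin{lemma}\label{l:pole}
For $i=0,1$ there is a constant $c_i\neq0$, depending only on $m$, $p$ and $L$, such that
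$$\sigma_i=c_i\,H_{m,\infty}H_{m,p-i}\;t^{m(m+1)}\epsilon^{-2m-1}+\text{monomials of larger weight}.$$
\end{lemma}

\begin{proof}
We label the index $k+\epsilon\in\mathcal W$ by the integer $k$, so that $-p-L\le k\le-p+L$. For a square matrix $X$ and a matrix $Z$ with $j$ columns, let
$$\Delta(X;Z)=(-1)^j\det\begin{pmatrix}X&Z\\Z^*&0\end{pmatrix}.$$
This equals $\det X\det(Z^*X^{-1}Z)$ when $X$ is invertible.

Separating the term $l=\epsilon$ in \eqref{eq:model1} and using \eqref{eq:addition}, we have
$$Y=Y'+\sum_{r\in\Integers}\epsilon^{-1}d_r\,g_rg_r^*.$$
Here $g_r$ is the vector of Fourier coefficients of $\varphi_r$ with indices in the above range. The matrix $Y'$ is holomorphic at $\epsilon=0$. At $t=\epsilon=0$ it is diagonal, with entry $1/k$ for $k\ne0$ and entry $0$ for $k=0$. The Cauchy--Binet formula gives
\begin{equation}\label{eq:CB}
\tau_i\det Y=\sum_{|U|=L+i}\ \sum_{V\subset\Integers\text{ finite}}\delta_U\,\epsilon^{-|V|}d_V\,\Delta\big(Y';[g_V,E_U]\big).
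\end{equation}
We find the term of least weight in this sum.

An index $r\in V$ contributes weight at least $|r|-m-\frac12$. So the unique best choice is $V=\{|r|\le m\}$, which gives the monomial $t^{m(m+1)}\epsilon^{-2m-1}$.

To estimate the columns of $E$, consider formal series in descending powers $w^{k+\epsilon}$. On these,
$$\mci^a\Phi^l=\frac{\Phi^{l+a}}{(l+1)\cdots(l+a)}.$$
For $l=k+\epsilon$ this has at most a simple pole at $\epsilon=0$, and it has one only if $k<0$ and $a\ge|k|$. Column $k$ of $E$ is the restriction to $\mathcal W$ of
$$B\Big(\Phi^l-\sum_{\nu<n-L}T_{\nu l}w^\nu\Big),$$
with $B$ as in \eqref{eq:model1}. The subtracted series is a formal combination of powers $\Phi^{l'}$ with $l'<n-L$, and its coefficients are polynomials in $\epsilon$. It therefore produces only simple poles, at orders $t^a$ with $a>p+L$. Thus the monomials in column $k$ have weight at least $\min(0,|k|-m-\frac12)$ if $k<0$, and at least $0$ if $k\ge0$.

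By \eqref{eq:model2}, $\delta_{k+\epsilon}$ is $t^{k+p}$ times a unit at $\epsilon=0$ if $k<0$. It is $t^{k+p}\epsilon^{-2}$ times a unit if $k\ge0$. Each column enters $\Delta$ twice. So an index $k\in U$ contributes weight at least
$$\begin{cases}
k+p,&k\le-p,\\
\min(k+p,\ p+|k|-2m-1),&-p<k<0,\\
k+p-2m-1,&k\ge0.
\end{cases}$$
The first of these is nonpositive, and the other two are positive because $p\ge2m+2$. Hence the unique best choice is $U=\{k<-q\}$, where $q=p-i$. For this set, $\delta_U$ is $t^{-L(L+1)/2}$ times a unit which does not depend on the obstacle.

It remains to compute the part of weight $0$ in $\Delta(Y';[g_V,E_U])$ for these sets $U$ and $V$. The polar terms of $E_U$ have positive weight, so we may set $t=0$ and then $\epsilon=0$. Now $E_U$ is supported in the rows belonging to $U$, where it is triangular with $1$ on the diagonal. Its effect is to delete those rows and columns. The vector $g_0$ similarly deletes the index $0$.

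Up to a nonzero constant independent of the obstacle, what remains is the Gram determinant of $z,\dots,z^m,\bar z,\dots,\bar z^m$ for the indefinite form
$$[f,g]=\sum_{k\ge-q}k\,\overline{f_k}\,g_k.$$
Here $f_k$ and $g_k$ denote Fourier coefficients. No upper limit is needed in the sum, since $L-p\ge mD$.

We may replace the monomials by Faber polynomials. For $1\le r,r'\le m\le q$, \eqref{eq:faber} gives
\begin{align*}
[F_r,F_{r'}]&=\sqrt{rr'}\Big(I_{rr'}-\sum_{k\le q}\overline{\Gamma_{rk}}\,\Gamma_{r'k}\Big),\\
[\overline{F_r},\overline{F_{r'}}]&=-\sqrt{rr'}\Big(I_{rr'}-\sum_{k\ge1}\Gamma_{rk}\overline{\Gamma_{r'k}}\Big),\\
[F_r,\overline{F_{r'}}]&=rr'\big(\overline{\gamma_{r'r}}-\overline{\gamma_{rr'}}\big)=0.
\end{align*}
The Gram determinant is thus $(-1)^m(m!)^2H_{m,q}H_{m,\infty}$, which proves the lemma.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm:grunsky}.}
Compare the coefficients of $t^{2m(m+1)}\epsilon^{-4m-2}$ in \eqref{eq:cross}, as we may by the choice of $N$. By Lemma \ref{l:pole}, only the leading monomials of the factors contribute. Cancelling $c_0c_1H_{m,\infty}\tilde H_{m,\infty}\ne0$ leaves $H_{m,p-1}\tilde H_{m,p}=\tilde H_{m,p-1}H_{m,p}$. \qed

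\section{Harmonic functions with the same distribution on circles}\label{s:circles}

For a power series $f$, let $f^*$ be the series with the conjugate coefficients.

\begin{lemma}\label{l:circles}
Let $\psi$ and $\tilde\psi$ be holomorphic near $0$, with $\psi(0)=\tilde\psi(0)=0$. Suppose that for every small $r>0$, the functions $\Re\psi(re^{i\theta})$ and $\Re\tilde\psi(re^{i\theta})$ have the same distribution with respect to $d\theta$. Then $\tilde\psi(y)=\psi(\omega y)$ or $\tilde\psi(y)=\psi^*(\omega y)$, for some $\omega$ with $|\omega|=1$.
\end{lemma}

\begin{proof}
Comparing second moments shows that corresponding Taylor coefficients of $\psi$ and $\tilde\psi$ have the same modulus. We may assume $\psi\not\equiv0$. Replacing a power of $y$ by a new variable, we may also assume that the exponents occurring in $\psi$ have greatest common divisor $1$. After two rotations and a common dilation, both series begin with $y^q/q$ for some $q\ge1$.

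Introduce the local coordinate $X=y+O(y^2)$ defined by $y\psi'(y)=X^q$. Write
$$y=Xe^{h(X)},\qquad \eta(X)=Xh'(X),$$
with $h(0)=0$. The series $\eta$ determines $\psi$. For $\omega^q=1$, replacing $\psi(y)$ by $\psi(\omega y)$ replaces $\eta(X)$ by $\eta(\omega X)$. Replacing $\psi$ by $\psi^*$ replaces $\eta$ by $\eta^*$. By our assumption on the exponents, the $q$ series $\eta(\omega X)$ with $\omega^q=1$ are distinct.

Let $\xi=e^{i\pi/q}$. The critical points of $\theta\mapsto\Re\psi(re^{i\theta})$ are the points at which $y\psi'(y)$ is real. For small $r$ there is exactly one on each curve $X=\xi^kx$, where $x>0$ and $k\in\Integers/2q\Integers$. Let $c_k(r)$ be the critical value, which is analytic at $r=0$, and put $R_k(x)=\Re\eta(\xi^kx)$. At the $k$th critical point,
\begin{equation}\label{eq:crit}
r=x\,e^{\Re h(\xi^kx)},\qquad rc_k'(r)=(-1)^kx^q,\qquad
\partial_\theta^2\Re\psi=-(-1)^kqx^q\,\frac{1+R_k(x)}{|1+\eta(\xi^kx)|^2}.
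\end{equation}
The first two identities show that knowing the germ $c_k$ is equivalent to knowing both the parity of $k$ and the germ $R_k$. By the third, the critical points are nondegenerate. For small $r$, the maxima are positive and the minima negative.

The density of the distribution has an inverse square root singularity at each critical value. Its coefficient is a fixed multiple of the sum of $|\partial_\theta^2\Re\psi|^{-1/2}$ over the critical points with that value. Distinct analytic germs take distinct values for small $r>0$. So the hypothesis and \eqref{eq:crit} show that, for each parity and each germ $R$, the sum
\begin{equation}\label{eq:amp}
\sum_{k\text{ of that parity},\ R_k=R}|1+\eta(\xi^kx)|
\end{equation}
is the same for $\psi$ and $\tilde\psi$. In particular, the same germs $R$ occur for each parity.

We now find a sum \eqref{eq:amp} with only one term. As power series,
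$$2R_k(\xi^lx)=\eta(\xi^{l+k}x)+\eta^*(\xi^{l-k}x).$$
Hence the set $\mathcal M=\{2R_k(\xi^lx):l\equiv k\bmod2\}$, which is the same for $\psi$ and $\tilde\psi$, is the sum set
$$\{\eta(\omega x):\omega^q=1\}+\{\eta^*(\omega x):\omega^q=1\}.$$
Order $\Complex[[x]]$ lexicographically by the real and imaginary parts of the coefficients. This order is compatible with addition, so the largest element of $\mathcal M$ has only one decomposition as such a sum. Write this element as $2R_k(\xi^lx)$, with $l\equiv k\bmod 2$.

If $k'\equiv k\bmod2$ and $R_{k'}=R_k$, then uniqueness of the decomposition gives $\eta(\xi^{l+k'}x)=\eta(\xi^{l+k}x)$. Hence $k'=k$ in $\Integers/2q\Integers$. The same argument applies to $\tilde\psi$. There is thus exactly one $\tilde k$ with the parity of $k$ and with $\tilde R_{\tilde k}=R_k$.

By \eqref{eq:amp}, the functions $1+\tilde\eta(\xi^{\tilde k}x)$ and $1+\eta(\xi^kx)$ have the same modulus for small real $x>0$. They also have the same real part. Their imaginary parts are analytic, so they agree up to a constant sign. Thus $\tilde\eta(X)$ equals $\eta(\xi^{k-\tilde k}X)$ or $\eta^*(\xi^{-k-\tilde k}X)$. Since $k\pm\tilde k$ is even, the lemma follows.
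\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{s:proof}

Let $\mco$ have degree $D$. By Theorem \ref{thm:moduli}, $\tco$ is also polynomial of degree $D$, and $|\tilde b_k|=|b_k|$ for all $k$. A rotation of the obstacle replaces $b_k$ by $\omega^{k+1}b_k$ with $|\omega|=1$. Reflection in the real axis replaces $b_k$ by $\overline{b_k}$. This settles the case in which at most one $b_k$ with $k\geq1$ is nonzero.

Suppose $D=2$ and $b_1\ne0$. Then $\Gamma_{11}=b_1$, $\Gamma_{12}=\sqrt2\,b_2$ and $\Gamma_{22}=b_1^2$, so
$$H_{2,2}=1-|b_1|^2-4|b_2|^2-|b_1|^4+|b_1^3-2b_2^2|^2.$$
By Lemma \ref{l:leading}, the real part of $b_1^3\overline{b_2}^{\,2}$ is the same for both obstacles, and so is its modulus. After a reflection these two numbers are equal. After a rotation $\tilde b_1=b_1$, and then $\tilde b_2=\pm b_2$. A rotation by $\pi$ changes this sign and fixes $b_1$. So the obstacles are congruent.

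Now let $D\ge3$. For small $y$ the point $\Phi(y)$ is large, so the branch of $\Phi^{-1}$ at infinity is defined there. Define $\psi$, holomorphic near $0$ with $\psi(0)=0$, by
$$\Phi^{-1}(\Phi(y))=b_Dy^{-D}e^{\psi(y)}.$$
Since $\Phi^{-1}(z)=z+O(1/z)$,
\begin{equation}\label{eq:epsi}
e^{\psi(y)}=b_D^{-1}\big(b_D+b_{D-1}y+\dots+b_1y^{D-1}+y^{D+1}\big)+O(y^{2D}).
\end{equation}
Let $P_j(m)=[y^j]e^{m\psi(y)}$. This is a polynomial in $m$, and it is $0$ for $j<0$.

We have $F_l(z)=\Phi^{-1}(z)^l+O(1/z)$, so $F_l(\Phi(y))=b_D^ly^{-lD}e^{l\psi(y)}+O(y^D)$. Both sides of \eqref{eq:faber} are Laurent polynomials, and comparing negative powers gives
\begin{equation}\label{eq:edge}
\Gamma_{lp}=\sqrt{p/l}\;b_D^l\,P_{lD-p}(l).
\end{equation}

Fix $j\ge0$, put $p=mD-j$, and let $m\to\infty$ through the integers. Since $D\geq3$, eventually $p\ge2m+2$. With $M=\Gamma^{(m,p-1)}$ and $v=(\Gamma_{lp})_{l\le m}$,
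$$1-\frac{H_{m,p}}{H_{m,p-1}}=\big\langle(I-MM^*)^{-1}v,v\big\rangle=|v|^2+\big\langle(I-M^*M)^{-1}M^*v,M^*v\big\rangle.$$
By \eqref{eq:edge}, $v$ is supported where $l\ge m-j/D$. The entries of $\Gamma$ decay exponentially, so $|M^*v|\le Ce^{-m/C}|v|$. As $\|M\|\le\|\Gamma\|<1$, we obtain
$$1-\frac{H_{m,p}}{H_{m,p-1}}=\big(1+O(e^{-m/C})\big)\,p\,|b_D|^{2m}\sum_{0\le a\le j/D}\frac{|P_{j-aD}(m-a)|^2}{(m-a)\,|b_D|^{2a}}.$$
The sum on the right is a rational function of $m$. By Theorem \ref{thm:grunsky} and the equality $|\tilde b_D|=|b_D|$, it is the same for both obstacles. Induction on $j$ now gives
$$|P_j(m)|^2=|\tilde P_j(m)|^2\qquad\text{for all } j\ge0\text{ and all real }m.$$

By Parseval's formula, for small $r>0$ and all real $m$,
$$\int_0^{2\pi}e^{2m\Re\psi(re^{i\theta})}\,\frac{d\theta}{2\pi}=\sum_{j\ge0}|P_j(m)|^2r^{2j}=\int_0^{2\pi}e^{2m\Re\tilde\psi(re^{i\theta})}\,\frac{d\theta}{2\pi}.$$
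Thus $\psi$ and $\tilde\psi$ satisfy the hypothesis of Lemma \ref{l:circles}. Reflecting $\mco$ replaces $\psi$ by $\psi^*$, so we may assume that $\tilde\psi(y)=\psi(\omega y)$ with $|\omega|=1$.

The coefficient of $y^{D+1}$ in \eqref{eq:epsi} then gives $\tilde b_D=\omega^{-D-1}b_D$. The coefficient of $y^{D-k}$ gives $\tilde b_k=\omega^{-k-1}b_k$ for $1\le k<D$. Hence $\tilde\Phi(w)=\omega^{-1}\Phi(\omega w)$, and $\tco$ is a rotation of $\mco$. \qed

\end{document}
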